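\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mf}{\mathcal{M}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\WF}{W\!F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{\bf Construction and singularity structure of the Yukawa model on two-dimensional globally hyperbolic spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Yukawa model is constructed non-perturbatively, at arbitrary coupling, as a locally covariant quantum field theory on all two-dimensional globally hyperbolic spacetimes. On each of them it has states whose $n$ point functions obey the microlocal spectrum condition, with singularities carried by null geodesics only. The two point function of the interacting Dirac field has the leading singularity of a free Hadamard state.
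\end{abstract}

\section{Introduction}

A curved spacetime has in general no vacuum, and the physical states of a quantum field have to be recognized by their short distance behaviour. For free fields this is well understood. Radzikowski \cite{Rad} expressed the Hadamard condition through the wave front set of the two point function. Kratzert \cite{Kra} and Hollands \cite{Hol} determined the wave front and polarization sets for the Dirac field; see also \cite{SV,Few}. The aim named at the end of \cite{Kra} was to understand interacting theories with fermions. For interacting fields Brunetti, Fredenhagen and K\"ohler \cite{BFK} proposed a microlocal spectrum condition on all $n$ point functions.

As far as formal power series go, this programme has been carried out \cite{BF,HW,Zahn}, and it led to the principle of local covariance \cite{BFV}. Much less is known beyond perturbation theory, even for superrenormalizable models, as Witten has pointed out \cite{Wit}. There are constructions of $P(\phi)_2$ on de Sitter space \cite{FHN,BJM} and with variable coefficients \cite{Dim}, and of the sine-Gordon model in its ultraviolet finite regime on Minkowski and de Sitter space \cite{BFR,CFM}. Local $S$-matrices are known for $\phi^4_2$ \cite{WMB}. In all these cases normal ordering removes the divergences. The Yukawa model needs an infinite mass renormalization. On two-dimensional Minkowski space it was constructed by Glimm and Jaffe \cite{Gli,GJ} and Schrader \cite{Sch}, and its Lorentz covariance was proved by McBryan and Park \cite{MP}. Those proofs rest on a conserved, semibounded Hamiltonian, which a general spacetime does not provide. We know of no earlier non-perturbative construction of this model on curved spacetimes, and of no proof of the microlocal spectrum condition for an interacting Dirac field on such spacetimes.

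Both are given here, in theorem~\ref{main}. The spacetime is an arbitrary globally hyperbolic surface. We assume no symmetry, analyticity or bounded geometry, and no smallness of the coupling.

The construction works in real time and uses no lower bound on the interacting energy. The time integral of the interaction is an operator valued path of H\"older exponent just below $1/2$. Such a path determines an evolution once its second iterated integral is known. This idea is due to Lyons \cite{Lyo}, and we use it in the form developed for unbounded operators in \cite{Dav,BG,DGHT}. The mass counterterm renormalizes the second iterated integral, so that causality and covariance need only be checked in second order of perturbation theory. The essential non-perturbative input is a new estimate: under the cutoff dynamics the particle number grows more slowly than any power of the cutoff. Its proof uses a variant of Glimm's dressing transformation \cite{Gli}. As in Nelson's argument for $P(\phi)_2$ \cite{Nel}, slow growth is then beaten by a power law rate of convergence.

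Section 2 introduces the spacetimes, the model and the microlocal spectrum condition. In section 3 we remove the cutoff on the flat cylinder, for couplings that depend on space and time. Section 4 contains the main theorem and its proof, and section 5 lists what remains open.

\section{Quantum field theory in two dimensions}

\subsection{Notions from geometry}

A \emph{spacetime} is a connected, oriented, time oriented, globally hyperbolic two-dimensional Lorentzian manifold $(\Mf,g)$ with a spin structure. An \emph{embedding} is an isometry onto a causally convex open subset which respects all these structures.

Let $\Cy=\R\times(\R/2\pi\Z)$ be the cylinder with points $x=(t,x^1)$, null coordinates $u_\pm=t\mp x^1$ and metric $du_+du_-$. Every spacetime is conformal to a causally convex open subset of the Minkowski plane or, if its Cauchy surfaces are compact, of $\Cy$; see \cite[section 3]{BGS} and the references there. Label the null geodesics by the points where they cross a given smooth spacelike Cauchy surface $\Sigma$. Then $\Mf$ becomes a causally convex open subset of $\Cy$, with
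\[
g=a^2\,du_+du_-,\qquad \Sigma=\{t=0\}\quad\text{or}\quad\Sigma=\{t=0,\ |x^1|<1\}.
\]
We call this a \emph{chart}. Spinors have chiral components $\psi_\pm$, which are periodic ($\nu=0$) or antiperiodic ($\nu=\frac12$) in $x^1$. For noncompact $\Sigma$ we take $\nu=\frac12$.

A \emph{conformal map} of $\Cy$ is a map $\chi(u_+,u_-)=(\chi_+(u_+),\chi_-(u_-))$, where the $\chi_\pm$ are increasing diffeomorphisms of $\R$ commuting with translation by $2\pi$. We put $\Omega=(\chi_+'\chi_-')^{1/2}$. By causal convexity, a null geodesic of $\Cy$ meets $\Mf$ in a connected set. An embedding, written in charts, therefore acts injectively on each of the two families of null geodesics. Near any compact set it thus agrees with a conformal map of $\Cy$.

\subsection{The free fields}

On $\Cy$ we take a massless scalar field and $d$ massless Dirac fields,
\begin{align*}
\phi(x)&=\frac{q_0+tp_0}{\sqrt{2\pi}}+\sum_{k\neq0}\frac{a_ke^{-i|k|t+ikx^1}+\text{h.c.}}{\sqrt{4\pi|k|}},&
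\psi_\pm(x)&=\sum_{n\in\Z+\nu}\frac{c_{\pm,n}e^{-inu_\pm}}{\sqrt{2\pi}},
\end{align*}
and put $\pi=\partial_t\phi$. The Fock vacuum is annihilated by the $a_k$, by $a_0=(q_0+ip_0)/\sqrt2$, by $c_{\pm,n}$ for $n>0$ and by $c^*_{\pm,n}$ for $n\le0$. A boson mode has the chirality $\operatorname{sgn}k$, taken to be $+$ for $k=0$. The square $\phi^2$ is normal ordered in the modes $k\neq0$ only, so it is covariant under the free Hamiltonian $H_0=H_{osc}+\frac12p_0^2\ge0$.

Let $N$ be one plus the number of particles, and put
\[
\D=\bigcap_k D(N^k),\qquad \D_\infty=\bigcap_kD\big((N+H_{osc})^k\big).
\]
The group $e^{-isH_0}$ acts on the Fr\'echet space $\D$, and $\D_\infty$ is its space of smooth vectors.

For a family of operators we write $A=\cO(\gamma)$ if for each $k$ there are $k',C$ with $\|N^kAN^{-k'}\|\le C\gamma$. We write $A=\cO_0(\gamma)$ if this holds for $k=0$. For operators that change $N$ by a bounded amount the two notions agree, and $k'-k$ can be taken independent of $k$. We often use the standard bound
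\begin{equation}\label{HS}
\|AN^{-j/2}\|\le C\|w\|_{\ell^2}
\end{equation}
for a Wick monomial $A$ of degree $j$ with kernel $w$. Test functions are always supported in a fixed bounded time interval, on which constants may depend.

For open $O\subset\Cy$, let $\fA_0(O)$ be the von Neumann algebra of the free fields in $O$. For a compact subset $\Delta$ of a surface $t=\text{const}$, let $\fA_0(\Delta)$ be that of the sharp time fields $\phi,\pi,\psi$ with test functions supported in $\Delta$.

Two kinds of unitaries will be needed \cite{Sha,Seg}. For a conformal map there is $Y_\chi$ with
\[
Y_\chi\phi(x)Y_\chi^*=\phi(\chi x),\qquad Y_\chi\psi_\pm(x)Y_\chi^*=\chi_\pm'(u_\pm)^{1/2}\psi_\pm(\chi x).
\]
It maps $\phi^2(x)$ to $\phi^2(\chi x)$ plus a smooth scalar function. Secondly, multiplication of $\psi_\pm$ by smooth phases $e^{i\alpha_\pm(u_\pm)}$, where $\alpha_\pm$ changes by an odd multiple of $\pi$ over a period, is implemented by a unitary between the Fock spaces for the two values of $\nu$. In both cases the Bogoliubov transformation preserves smooth Cauchy data, and its pair creation part has a rapidly decreasing kernel. Hence these unitaries and their inverses are $\cO(1)$ and preserve $\D_\infty$.

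\subsection{The Yukawa interaction}

The model on $\Mf$ has the Lagrangian
\begin{equation}\label{lagr}
\tfrac12g^{\mu\nu}\partial_\mu\phi\,\partial_\nu\phi-\tfrac12(m_0^2+\kappa R)\phi^2+i\overline\psi\gamma^\mu\nabla_\mu\psi-\big(\psi_+^*(m+\lambda\phi)\psi_-+\text{h.c.}\big).
\end{equation}
Here $m_0^2,\kappa$ are real numbers and $m,\lambda$ are complex $d\times d$ matrices. Scalar and pseudoscalar couplings are both included. The kinetic terms are conformally invariant, so in a chart the metric appears only in the coefficients of the other terms.

\begin{defi}
A \emph{coupling} is a pair $f=(\sigma,P)$, where $\sigma=m(x)+\lambda(x)\phi$ is matrix valued and $P$ is a real polynomial in $\phi$ of degree at most two. Unless stated otherwise, all coefficients lie in $C_0^\infty(\Cy)$. The interaction density is $\psi_+^*\sigma\psi_-+\text{h.c.}+P$.
\end{defi}

We write $\psi_+^*\sigma\psi_-+\text{h.c.}=\sigma_AO_A$, summed over $A$. The \emph{vertices} $O_A$ are the fields $J$ and $\phi J$, where $J$ is one of the $\psi^*_{+,i}\psi_{-,j}$ or its adjoint. Norms of $\sigma$ and $P$ refer to their coefficients.

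Let $\rho\ge0$ be smooth, even in each variable, supported in the unit disc and of integral one. Put $\rho_\Lambda=\Lambda^2\rho(\Lambda\,\cdot)$. The cutoff $\Lambda$ runs through the powers of $2$, and $K=\Lambda^4$. A superscript $K$ means that each free field is convolved with $\rho_K$. The cutoff Hamiltonian in the interaction picture is $H_\Lambda(t)=V_\Lambda(t)+Q_\Lambda(t)$, where
\begin{equation}\label{ham}
\begin{split}
V_\Lambda(t)&=\int\sigma_A\,(\rho_\Lambda*O_A^K)\,dx^1,\\
Q_\Lambda(t)&=\int\Big(P+\frac{\log\Lambda}{2\pi}\tr\sigma^*\sigma+e_\Lambda\tr\lambda^*\lambda\Big)^{\!K}dx^1 .
\end{split}
\end{equation}
The real numbers $e_\Lambda=O(\log^2\Lambda)$ will be fixed in section 3.1.

For fixed $\Lambda$, the operator $H_\Lambda(t)N^{-1}$ is bounded, and $H_\Lambda(t)$ changes $N$ by at most $3$. The Dyson series therefore converges on finite particle vectors for short times and defines a unitary propagator $U_\Lambda(t,s)$. Since $[H_\Lambda,N^k]N^{-k}$ is bounded, $U_\Lambda$ preserves each $D(N^k)$. An operator in $\fA_0(O)'$ commutes weakly with polynomials in the fields in $O$, and hence with the Dyson series. So $U_\Lambda(t,s)$ is an even element of $\fA_0(O)$ whenever $O$ contains the closed $2/\Lambda$-neighbourhood of the part of $\supp f$ between the times $s$ and $t$.

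\subsection{The microlocal spectrum condition}

We use the convention $\widehat u(\xi)=u(e^{i\xi x})$, which gives the signs of \cite{Rad,Kra}.

\begin{defi}
Consider finite graphs with vertices $1,\dots,n$ whose edges run from smaller to larger vertices. Represent each edge $e:i\to j$ by a null geodesic from $x_i$ to $x_j$, possibly of length zero, with a parallel, future directed null covector $k_e$ cotangent to it. Let $\Gamma_n$ be the set of nonzero $(x_1,\xi_1;\dots;x_n,\xi_n)$ for which there is such a graph with
\[
\xi_i=\sum_{e\text{ leaving }i}k_e(x_i)-\sum_{e\text{ entering }i}k_e(x_i).
\]
A state satisfies the \emph{microlocal spectrum condition} if all its $n$ point functions have wave front set in $\Gamma_n$.
\end{defi}

This is the strong form of the condition of \cite{BFK}, since only null geodesics are admitted as edges. The \emph{Hadamard set} $\mathcal H\subset\Gamma_2$ consists of the points obtained from a single edge.

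For a vector valued distribution $u$, Dencker's polarization set \cite{Den} consists of the $(x,\xi;w)$ such that $w$ is annihilated at $(x,\xi)$ by the principal symbol of every classical pseudo-differential operator $A$ of order zero with $Au$ smooth. For the two point function of a Hadamard state of the free Dirac field, the fibre over a point of $\mathcal H$ is spanned by $\xi_\mu\gamma^\mu$, with the second spinor index parallel transported along the geodesic \cite{Kra,Hol}. For $d$ fields we tensor with the unit matrix and call the resulting line the \emph{free polarization}.

\section{Removal of the cutoff}

\subsection{The first two orders}

We give $V_\Lambda$ degree one and $Q_\Lambda$ degree two. The first terms of the Dyson series are then
\[
D_1^\Lambda(f)=-i\int V_\Lambda\,dt,\qquad D_2^\Lambda(f)=-\iint_{t>t'}V_\Lambda(t)V_\Lambda(t')\,dt\,dt'-i\int Q_\Lambda\,dt .
\]
They also make sense for nonsmooth couplings.

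Expand a vertex as $O(x)=\sum_{p\in\Z^2}(O_p+tO'_p)e^{-ipx}$, where $O'_p$ comes from the zero mode. For a fixed boson mode, $p$ determines both fermion modes. So \eqref{HS} gives
\begin{equation}\label{L2}
O^K(h)=\cO(\|h\|_2\log^{1/2}K).
\end{equation}
We also have, and likewise for $O'_p$,
\begin{equation}\label{modes}
O_p,\ O_p^K=\cO(\log(2+|p|)),\qquad O_p-O_p^K=\cO(K^{-1/2}\la p\ra).
\end{equation}
To see this, fix $p$ and the chirality of the boson. The fermion of the other chirality then has a fixed mode. The terms with boson momentum $|k|\le4\la p\ra$ are estimated by \eqref{HS}. In the other terms the energies of the boson and the remaining fermion almost cancel, so one is created and the other annihilated. A sum of such terms is bounded by $N$ times its largest coefficient. Finally, the cutoff multiplies each term by a factor within $C((\la k\ra+\la p\ra)/K)^{1/2}$ of $1$. The same bounds hold if one instead drops the boson modes $|k|>K$.

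In particular $\iint F(x,y)O_A(x)O_B(y)=\cO(\|F\|_*)$. Here $\|F\|_*$ is the sum over $p,p'\in\Z^2$ of the moduli of the Fourier transforms of $F,tF,t'F,tt'F$, weighted with $\log(2+|p|)\log(2+|p'|)$.

For $z\in\R^2$ with null coordinates $z_\pm$ put
\[
w(z)=-\frac1{4\pi^2(z_+-i0)(z_--i0)}.
\]
Let $G_J(x-y)$ be the product of the vacuum expectation of $J(x)J^*(y)$ with the two point function of the nonzero modes of $\phi$. Its Fourier coefficients grow logarithmically. Therefore $G_{J,\eta}(b)=\int b(z/\eta)G_J(z)\,dz$ is $O(\log\eta^{-1})$ for $b$ in a bounded subset of $C_0^\infty(\R^2)$.

\begin{lem}\label{ope}
Let $b$ range over a bounded subset of $C_0^\infty(\Cy\times\R^2)$, let $F(x,y)=b(x,(x-y)/\eta)$, and let $i,j\in\{0,1\}$. As $\eta\to0$,
\begin{multline*}
\iint F(x,y)\,(\phi^iJ)(x)\,(\phi^jJ')(y)\\
=\delta_{J',J^*}\int\Big(\la w,b(x,\cdot)\ra\,\phi^{i+j}(x)+ij\,G_{J,\eta}(b(x,\cdot))\Big)dx+\cO(\eta^{1/3}).
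\end{multline*}
\end{lem}

\begin{proof}
For every $r$ we have $|\widehat F(p,p')|\le C\eta^2\la\eta p\ra^{-r}\la p+p'\ra^{-r}$. By \eqref{modes}, we may drop the boson modes $|k|>\eta^{-4}$ at a cost $\cO(\eta^{1/2})$. Now apply Wick's theorem.

Fix the boson modes first. If no fermions are contracted, the fermion kernel has $\ell^2$ norm $O(\eta)$. If one pair is contracted, we sum $\widehat F$ over one null component of $p$. The resulting kernel is bounded by $C\eta\la\eta n\ra^{-2}\la n+n'\ra^{-2}$, up to shifts of $n,n'$, and has $\ell^2$ norm $O(\eta^{1/2})$. Summation over the boson modes, in $\ell^2$ for external ones and in $\ell^1$ for contracted ones, costs a factor $\log\eta^{-1}$. By \eqref{HS} all these terms are $\cO(\eta^{1/3})$.

Both fermion pairs can be contracted only if $J'=J^*$. This gives the distribution $w_\Cy(z)=(2\pi)^{-2}\sum e^{-inz_+-in'z_-}$, summed over a quadrant of a unit lattice. The corresponding integral over the quadrant is $w$. Comparing the Riemann sum with the integral, we get
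\[
\int b(x,z/\eta)\,w_\Cy(z)\,e^{ipz}dz=\la w,b(x,\cdot)\ra+O\big(\min(1,\eta\la p\ra)\big),
\]
and the same for all $x$-derivatives. We may thus replace each uncontracted $\phi(y)$ by $\phi(x)$ and $w_\Cy$ by $w$. For $i=j=1$ the error has a kernel bounded by
\[
C\min(1,\eta\la k'\ra)\,\la k\pm k'\ra^{-2}\la k\ra^{-1/2}\la k'\ra^{-1/2},
\]
whose $\ell^2$ norm is $O(\eta^{1/2})$. For $i+j\le1$, and for the zero mode, the error is $\cO(\eta)$. Contraction of the nonzero boson modes gives the term $G_{J,\eta}$.
\end{proof}

Let $\vartheta(s)=\iint_{x^0-y^0<s}\rho(x)\rho(y)$. This is a smooth step function with $\vartheta(s)+\vartheta(-s)=1$ and $\vartheta(s)=1$ for $s\ge2$. For a function $\tau$ on $\Cy$ with $d\tau=\frac12(a_+du_++a_-du_-)$ and $a_\pm>0$, define
\[
T^\tau_\eta(\sigma)=-\iint\vartheta\Big(\frac{\tau(x)-\tau(y)}\eta\Big)\sigma_A(x)\sigma_B(y)O_A(x)O_B(y).
\]

\begin{lem}\label{anom}
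There are real functions $g^\tau_\eta=O(\log\eta^{-1})$, independent of $\sigma$ and constant if the $a_\pm$ are constant, such that
\[
T_\eta^\tau(\sigma)-T^t_\eta(\sigma)=\frac i{4\pi}\int\log(a_+a_-)\tr\sigma^*\sigma+i\int g^\tau_\eta\tr\lambda^*\lambda+\cO(\eta^{1/3}).
\]
\end{lem}

\begin{proof}
The difference of the two step functions is antisymmetric in $x,y$. So only the commutator $[O_A(x),O_B(y)]$ contributes, and this is supported on causally related pairs. On such pairs the step functions agree unless $|x-y|\le C\eta$. We can therefore insert a factor $\beta((x-y)/\eta)$, with $\beta\in C_0^\infty$ even and equal to $1$ on a large disc.

Lemma~\ref{ope} now applies, with $b(x,z)=\sigma_A(x)\sigma_B(x)b_0(x,z)+O(\eta)$ and
\[
b_0=\beta(z)\Big[\vartheta\big(\tfrac12(a_+z_++a_-z_-)\big)-\vartheta\big(\tfrac12(z_++z_-)\big)\Big].
\]
The function $b_0$ is real and odd in $z$. The odd part of $w$ is
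\[
-\frac i{4\pi}\Big(\delta(z_+)\,\mathrm{pv}\frac1{z_-}+\delta(z_-)\,\mathrm{pv}\frac1{z_+}\Big),
\]
and $dz=\frac12dz_+dz_-$. Frullani's integral $\int_\R(\vartheta(as)-\vartheta(s))\,ds/s=\log a$ gives $\la w,b_0\ra=-\frac i{8\pi}\log(a_+a_-)$. The sum over $A,B$ produces $2\tr\sigma^*\sigma$. Finally $G_{J,\eta}(b_0)$ is imaginary, since $G_J(-z)=\overline{G_J(z)}$.
\end{proof}

We fix the constants in \eqref{ham} by $e_2=0$ and $e_{2\Lambda}-e_\Lambda=g^{2t}_{1/\Lambda}$ for large $\Lambda$, and put
\[
\|f\|=\|\sigma\|_{H^{1/20}}+\|P\|_{L^{5/4}}^{1/2}.
\]

\begin{thm}\label{second}
There are $\theta>0$ and operators $D_1(f),D_2(f)$, continuous in $(\sigma,P)\in H^{1/20}\times L^{5/4}$, such that for $j=1,2$
\[
D_j^\Lambda(f)=\cO(\|f\|^j),\qquad D_j^\Lambda(f)-D_j(f)=\cO(\Lambda^{-\theta}\|f\|^j).
\]
For smooth $f$ we have $D_1(f)=-i\int\sigma_AO_A$ and
\begin{equation}\label{D2}
D_2(f)=\lim_{\Lambda\to\infty}\Big[T^t_{1/\Lambda}(\sigma)-i\int\Big(P+\frac{\log\Lambda}{2\pi}\tr\sigma^*\sigma+e_\Lambda\tr\lambda^*\lambda\Big)\Big].
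\end{equation}
\end{thm}

\begin{proof}
\emph{The term $P$.} It enters linearly. We have
\[
\sum_{k+k'=l,\ \max(|k|,|k'|)>K}\la k\ra^{-1}\la k'\ra^{-1}\le CK^{-1/10}\la l\ra^{-4/5},
\]
and at fixed time the Fourier coefficients of an $L^{5/4}$ function lie in $\ell^5$. So \eqref{HS} and H\"older's inequality show that $\int P^K=\cO(\|P\|_{5/4})$ converges at a power rate. From now on let $P=0$. Then $D_j^\Lambda$ is a real form of degree $j$ in $\sigma$.

\emph{A bound in $L^2$.} We claim that $D_j^\Lambda=\cO(\|\sigma\|_2^j\log^C\Lambda)$. For $j=1$ this is \eqref{L2}. For the counterterms it follows from $\phi^K(x)=\cO(\log^{1/2}K)$. For the iterated integral, cut the triangle $t>t'$ into dyadic squares $I^+\times I^-$, where $I^\pm$ are the halves of a dyadic interval $I$. By \eqref{L2} and the Cauchy--Schwarz inequality, each generation of squares contributes $\cO(\|\sigma\|_2^2\log\Lambda)$. What remains after $n$ generations is $\cO(\Lambda^C2^{-n}\|\sigma\|_2^2)$. Take $n$ to be a multiple of $\log\Lambda$.

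\emph{A bound for smooth $\sigma$.} The iterated integral is $-\iint F_\Lambda O_A^KO_B^K$, where
\[
F_\Lambda=(1_{t>t'}\,\sigma_A\otimes\sigma_B)*(\rho_\Lambda\otimes\rho_\Lambda).
\]
Both $F_\Lambda$ and $\vartheta(\Lambda(t-t'))\sigma_A\otimes\sigma_B$ have Fourier transforms bounded by
\[
C\la p^0\ra^{-1}\la p^0/\Lambda\ra^{-r}\la p^1\ra^{-r}\la p+p'\ra^{-r}.
\]
Their difference is an average of step functions multiplied by smooth functions of size $O(1/\Lambda)$. It therefore also obeys this bound with $\Lambda^{-1}$ in place of $\la p^0/\Lambda\ra^{-r}$, and its norm $\|\cdot\|_*$ is $O(\Lambda^{-1/2})$. By \eqref{modes}, removing the superscripts $K$ costs $\cO(\Lambda^{-1/2})$ as well. Thus $D_2^\Lambda$ differs from the bracket in \eqref{D2} by $\cO(\Lambda^{-1/2})$.

Lemma~\ref{anom} with $\tau=2t$ shows that the bracket changes by $\cO(\Lambda^{-1/3})$ when $\Lambda$ is doubled. Only finitely many derivatives of $\sigma$ were used. Hence for some $s$
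\[
D_j^{2\Lambda}-D_j^\Lambda=\cO(\Lambda^{-1/3}\|\sigma\|_{H^s}^j),
\]
the case $j=1$ being immediate from \eqref{modes}.

\emph{Interpolation.} Split $\sigma$ by mollification at frequency $\Lambda^\gamma$. The smooth part has $H^s$ norm at most $C\Lambda^{\gamma s}\|\sigma\|_2$. The rest has $L^2$ norm at most $C\Lambda^{-\gamma/20}\|\sigma\|_{H^{1/20}}$. For small $\gamma$, the two bounds and polarization give $D_j^{2\Lambda}-D_j^\Lambda=\cO(\Lambda^{-\theta}\|f\|^j)$. Now sum over $\Lambda$.
\end{proof}

\subsection{Growth of the particle number}

\begin{thm}\label{number}
Let $f$ range over a bounded set of smooth couplings, and $s,t$ over a bounded interval. For all $k\in\mathbb N$ and $\eps>0$,
\[
\|N^kU_\Lambda(t,s)N^{-k}\|\le C_{k,\eps}\Lambda^\eps .
\]
\end{thm}

\begin{proof}
We shall correct the number operator so that its logarithmic derivative is at most a small multiple of $L=\log\Lambda$.

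\emph{Step 1: notation.} Fix $\mu\ge1$, and let $\Lambda$ be large in terms of $\mu$ and the order of the moment. Expand the time zero scalar field in oscillators of frequency $\omega_k=\max(|k|,\mu)$. Let $H_\mu$ and $N_\mu$ be the corresponding free Hamiltonian and number operator. Only finitely many modes are changed, so equal powers of $N$ and $1+N_\mu$ define equivalent norms. Put $\cN=N_\mu+L^{10}$.

All operators below change $\cN$ by a bounded amount. We write $A\lesssim\gamma\cN^s$ if $\|A\cN^{-s}\|\le C\gamma$ with $C$ independent of $\Lambda$ and $\mu$. Such bounds can be multiplied, and they follow from the corresponding form bounds. Constants that depend on $\mu$ are denoted $C_\mu$.

Up to a scalar, the Hamiltonian in the Schr\"odinger picture is $H_\mu+V(t)+B(t)$. Here $V$ comes from $V_\Lambda$, and $B$ from $Q_\Lambda$ and $H_0-H_\mu$. The quadratic part of $Q_\Lambda$ has a kernel bounded by $CL(\omega_k\omega_{k'})^{-1/2}\la k\pm k'\ra^{-2}$, and $\sum\omega_k^{-2}\le C/\mu$. The linear part is estimated in the same way. Hence, if $b$ is a creation or annihilation operator of the boson mode $k$,
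\begin{equation}\label{B}
[B,\cN]\lesssim(C_\mu+L\mu^{-1/2})\cN,\qquad[B,b]\lesssim C_\mu L\,\omega_k^{-1}\cN^{1/2}.
\end{equation}

The operator $V$ is a sum of monomials $bcc'$. Here $b$ is as above or equal to $1$, and $c,c'$ are fermionic mode operators of opposite chirality, with modes $n,n'$. Let $l$ be the total momentum and $g_n=\la n/K\ra^{-1}$. The coefficient of the monomial and its time derivative are bounded by
\begin{equation}\label{coef}
C\la l\ra^{-2}\,g_k\omega_k^{-1/2}\,g_ng_{n'},
\end{equation}
with $g_k\omega_k^{-1/2}$ omitted if $b=1$. The constant is independent of $\mu$. Indeed, the mollifier involves only times $|t'|\le2/\Lambda$, and $\omega_k^{1/2}|\sin(kt')/k|\le2\omega_k^{-1/2}$ for $\Lambda\ge\mu$.

Order the fermions so that $c$ has the chirality of $b$. For each factor, energy equals momentum times chirality, up to an error at most $\mu$ for the boson. The energy $e$ of the monomial, defined by $[H_\mu,bcc']=e\,bcc'$, therefore satisfies
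\begin{equation}\label{energy}
|e|\ge|l-2p'|-\mu,
\end{equation}
where $p'$ is the momentum of $c'$.

\emph{Step 2: strings.} A \emph{string} is an operator $Z=zc+\sum_bz_b\,b\,c_b$ with $|z|\le1$ and $|z_b|\le g_k\omega_k^{-1/2}$, in which each fermion mode occurs a bounded number of times. If the $\gamma_k$ are distinct modes satisfying the anticommutation relations and $Z=\sum z_ka_k\gamma_k$, then
\[
Z^*Z+ZZ^*=\sum|z_k|^2(a_k^*a_k+\gamma_k\gamma_k^*).
\]
Apart from the term $zc$, a string is a sum of boundedly many such operators and their adjoints. Also $\sum g_k/\omega_k\le CL$. So if all frequencies in $Z$ are at least $\omega$, then
\begin{equation}\label{string}
Z^*Z+ZZ^*\le C(N_\mu/\omega+L).
\end{equation}
In particular $Z\lesssim\mu^{-1/2}\cN^{1/2}$. By \eqref{coef}, the commutator of $V$ with a fermionic mode operator is a combination of strings whose coefficients have bounded $\ell^1$ norm. Thus
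\begin{equation}\label{Vc}
[V,c]\lesssim\mu^{-1/2}\cN^{1/2}.
\end{equation}

\emph{Step 3: the first correction.} Let $\Gamma$ multiply each monomial of energy $e$ by $(1-ie)^{-1}$. It preserves symmetry, and $i[H_\mu,\Gamma A]=\Gamma A-A$. Put $A_1=\Gamma(i[V,\cN])$. By \eqref{coef} and \eqref{energy},
\begin{equation}\label{A1}
A_1=\sum_j\gamma_jZ_jc'_j,\qquad\sum_j|\gamma_j|\le C(L+\mu)\le CL .
\end{equation}
Here $j$ fixes $l$ and $c'$, and $Z_j$ is a string whose terms all have the same total momentum. The same holds for $\partial_tA_1$. So $A_1,\partial_tA_1\lesssim L\cN^{1/2}$. Since $\sum\omega_k^{-3/2}$ converges, \eqref{B} gives $[B,A_1]\lesssim C_\mu L^2\cN^{1/2}$.

We turn to $[V,A_1]$. The terms $Z_j[V,c_j']$ contribute $\lesssim L\mu^{-1}\cN$ by \eqref{Vc}. For a string of fixed total momentum,
\[
[V,Z]=z[V,c]+\sum_bz_b\,b\,[V,c_b]+\sum_bz_b\,[V,b]\,c_b .
\]
Up to strings, the first sum is an $\ell^1$ combination, of bounded norm, of operators
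\[
T=\sum_{b,b'}z_{bb'}\,bb'\,c_{bb'},\qquad|z_{bb'}|\le g_kg_{k'}(\omega_k\omega_{k'})^{-1/2},
\]
again of fixed total momentum. When one boson is held fixed, the sum over the other is a string.

Split $T$ according to which frequency is smaller. Each part has the form $\sum_bg_k\omega_k^{-1/2}\,b\,Z_b$, where $Z_b$ contains only frequencies $\ge\omega_k$. Reordering two boson operators costs only a bounded term of norm $O(L)$. For the terms with $b=a_k^*$, the Cauchy--Schwarz inequality and \eqref{string} bound the matrix element between $\Phi$ and $\Psi$ by
\begin{align*}
\|N_\mu^{1/2}\Phi\|\Big(\sum_k\frac{g_k^2}{\omega_k}\|Z_b\Psi\|^2\Big)^{1/2}
&\le C\|N_\mu^{1/2}\Phi\|\,\|(N_\mu/\mu+L^2)^{1/2}\Psi\|.
\end{align*}
For $b=a_k$, move $b$ to the right and take adjoints. It follows that $T\lesssim\mu^{-1/2}\cN$. Altogether
\begin{equation}\label{VA1}
i[V,A_1]=F+E,\qquad E\lesssim L\mu^{-1/2}\cN,
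\end{equation}
where $F$ is the symmetric part of $i\sum_j\gamma_j\sum_bz_b[V,b]\,c_b\,c_j'$. This operator is quartic in the fermions and contains no bosons.

\emph{Step 4: the second correction.} Put $A_2=\Gamma F$. Fix $j$, $b$ and the total momentum $l_1$ of the monomial of $V$. Then one mode $n$ remains free in $[V,b]$. The two fermions in $[V,b]$ have opposite chirality, so the energy is $\pm2n$ plus a constant. The sum over $n$ of $g_n|1-ie|^{-1}$ is at most $CL$. The remaining sums are $\sum\la l_1\ra^{-2}$, $\sum g_k/\omega_k$ and $\sum|\gamma_j|$.

Hence $A_2$ and $\partial_tA_2$ are combinations of quartic fermion monomials with coefficients of $\ell^1$ norm at most $CL^3$. They have operator norm $O(L^3)$, we have $[B,A_2]=0$, and \eqref{Vc} gives $[V,A_2]\lesssim L^3\cN^{1/2}$.

\emph{Step 5: conclusion.} Put $\mathcal L=\cN+A_1+A_2$. In $\dot{\mathcal L}=\partial_t\mathcal L+i[H_\mu+V+B,\mathcal L]$ the terms $i[V,\cN]$ and $F$ cancel, leaving
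\[
\dot{\mathcal L}=i[B,\cN]+(1+\partial_t)(A_1+A_2)+i[B,A_1]+E+i[V,A_2].
\]
Since $\cN^{1/2}\ge L^5$,
\[
\mathcal L-\cN\lesssim L^{-4}\cN,\qquad\dot{\mathcal L}\lesssim(C_\mu+L\mu^{-1/2})\cN .
\]
For large $\Lambda$ the expectations of $\mathcal L^{2k}$ and $\cN^{2k}$ thus agree within a factor $2$. Along a solution of the Schr\"odinger equation,
\[
\Big|\frac d{dt}\la\mathcal L^{2k}\ra\Big|\le C_k(C_\mu+L\mu^{-1/2})\la\mathcal L^{2k}\ra ,
\]
with $C_k$ independent of $\mu$. The free evolution is bounded on $D(N^k)$ for bounded times. So Gronwall's inequality gives
\[
\|N^kU_\Lambda(t,s)N^{-k}\|\le C_{\mu,k}\,L^{10k}\Lambda^{C_k|t-s|\mu^{-1/2}}.
\]
Now choose $\mu$ large.
\end{proof}

\subsection{The propagator}

A family of couplings is called \emph{controlled} if it is bounded in $L^\infty\cap H^{1/4}$ and supported in a fixed bounded time interval. This property survives multiplication by functions that are bounded in $L^\infty$ and in variation, since these are bounded in the algebra $L^\infty\cap H^{1/4}$.

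For $I=[s,t]$, let $\omega(I)$ be the area of the part of $\supp f$ with time in $I$. Interpolation between $L^2$ and $H^{1/4}$ gives, uniformly on controlled families,
\begin{equation}\label{control}
\|f1_I\|\le C\omega(I)^{2/5}.
\end{equation}
We write $D_j^\Lambda(t,s)=D_j^\Lambda(f1_I)$. More generally, $D_j^\Lambda(t,s)$ is the term of degree $j$ in the Dyson series of $U_\Lambda(t,s)$. For $s<r<t$ we have Chen's relation
\[
D_j^\Lambda(t,s)=\sum_iD_i^\Lambda(t,r)D^\Lambda_{j-i}(r,s).
\]
The next lemma is a version of the a priori estimate of \cite{BG,DGHT}.

\begin{lem}\label{davie}
Uniformly in $\Lambda$ and in a controlled family of smooth couplings,
\[
R(t,s):=U_\Lambda(t,s)-1-D_1^\Lambda(t,s)-D_2^\Lambda(t,s)=\cO_0(\omega(I)^{6/5}).
\]
\end{lem}

\begin{proof}
We omit $\Lambda$. Replace $\omega(I)$ by $\omega(I)+\gamma|I|$ with $\gamma>0$; we let $\gamma\to0$ at the end. Put $\epsilon=\omega(I)^{2/5}$. By theorem~\ref{second} and \eqref{control}, there is a power $A$ of $N$ such that $\|A^iD_jA^{-i-j}\|\le C\epsilon^j$ on all subintervals of $I$, for $i+j\le3$. Let $\varrho(t,s)=\|R(t,s)A^{-3}\|$, $R_1=U-1$ and $R_2=U-1-D_1$. Chen's relation gives
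\[
R(t,s)=U(t,r)R(r,s)+R(t,r)+R_2(t,r)D_1(r,s)+R_1(t,r)D_2(r,s).
\]
Fix $b\in(0,1)$. On the spectral subspace $A>b/\epsilon$ use $\|U\|=1$. On its complement use $R_2=D_2+R$ and $R_1=D_1+D_2+R$. This gives
\[
\|R_j(t,r)A^{-j}\|\le C_b\epsilon^j+(b/\epsilon)^{3-j}\varrho(t,r),\qquad j=1,2,
\]
and so
\[
\varrho(t,s)\le\varrho(r,s)+(1+Cb)\varrho(t,r)+C_b\,\omega(I)^{6/5}.
\]
Choose $b$ with $2+Cb<2^{6/5}$, choose $r$ to bisect $\omega$, and iterate. For fixed $\Lambda$, $f$ and $\gamma$ we have $\varrho=O(|I|^2)=O(\omega(I)^2)$, so the remainder of the iteration tends to zero.
\end{proof}

\begin{thm}\label{prop}
For every smooth coupling $f$, the $U_\Lambda(t,s)$ converge to a unitary propagator $U_f(t,s)=\cO(1)$, and $U_\Lambda-U_f=\cO(\Lambda^{-\theta'})$ for some $\theta'>0$. If $f$ depends smoothly on parameters, then $U_f(t,s)\Psi$ is smooth in the parameters with values in $\D$, for each $\Psi\in\D$. All parameter derivatives of $U_f$ are $\cO(1)$ and are the limits of those of $U_\Lambda$. These statements hold locally uniformly in $s,t$ and the parameters.
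\end{thm}

\begin{proof}
Divide $[s,t]$ into intervals $I_i=[t_{i-1},t_i]$ of length $\delta$. If the $A_i$ are unitary and $U$ is a propagator, then
\begin{equation}\label{tele}
\|(A_n\cdots A_1-U(t,s))\Psi\|\le\sum_i\|(A_i-U(t_i,t_{i-1}))\,U(t_{i-1},s)\Psi\|.
\end{equation}
Take $U=U_\Lambda$ and $A_i=U_{2\Lambda}(t_i,t_{i-1})$. Theorems \ref{second} and \ref{number} and lemma~\ref{davie} give
\[
U_{2\Lambda}-U_\Lambda=\cO_0\big(\Lambda^\eps\delta^{-1}(\Lambda^{-\theta}+\delta^{6/5})\big).
\]
For $\delta\approx\Lambda^{-\theta/2}$ this is a negative power of $\Lambda$. The inequality $\|N^k\Phi\|^2\le\|\Phi\|\,\|N^{2k}\Phi\|$ and theorem~\ref{number} turn it into $\cO(\Lambda^{-\theta'})$. The same holds for the adjoints. This proves the first statement.

Let $\partial^\alpha$ be a parameter derivative. We first show that
\begin{equation}\label{lyons}
\partial^\alpha D_j^\Lambda(t,s)=\cO(|t-s|^{2j/5})\quad\text{uniformly in }\Lambda.
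\end{equation}
For $j\le2$ this follows from theorem~\ref{second} by multilinearity. For $j\ge3$ we use Lyons' argument and induct on $j$. By Chen's relation, bisecting the interval changes $\partial^\alpha D_j^\Lambda$ by $\cO(|t-s|^{2j/5})$. Since $2j/5>1$, the errors from repeated bisection are summable. The remainder tends to zero, because $\partial^\alpha D_j^\Lambda=\cO(|t-s|^2)$ for fixed $\Lambda$.

Duhamel's formula and theorem~\ref{number} give the crude bound $\partial^\alpha U_\Lambda=\cO(\Lambda^{C_\alpha})$. They also give
\[
U_\Lambda(t,s)-\sum_{j\le n}D_j^\Lambda(t,s)=-i\int_s^tU_\Lambda(t,r)\big[V_\Lambda(r)D_n^\Lambda+Q_\Lambda(r)(D_n^\Lambda+D_{n-1}^\Lambda)\big](r,s)\,dr .
\]
Let $|t-s|\le\Lambda^{-\eps}$, and take $n$ large in terms of $\alpha$ and $\eps$. Then \eqref{lyons} shows that $\partial^\alpha U_\Lambda(t,s)=\cO(1)$.

A bounded time interval consists of $O(\Lambda^\eps)$ such short ones. The Leibniz rule expresses $\partial^\alpha U_\Lambda$ as a sum of $O(\Lambda^{|\alpha|\eps})$ terms. Each term has at most $|\alpha|$ differentiated short propagators, separated by undifferentiated ones, which are $\cO(1)$. As $\eps$ is arbitrary, $\partial^\alpha U_\Lambda=\cO(\Lambda^\eps)$ for every $\eps>0$. Finally, interpolate the parameter derivatives of order $|\alpha|$ of $U_{2\Lambda}-U_\Lambda$ between those of order $0$ and $2|\alpha|$. They are bounded by a negative power of $\Lambda$, which completes the proof.
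\end{proof}

Lemma~\ref{davie} and the localization of $U_\Lambda$ pass to the limit. From \eqref{tele} we obtain two principles for smooth couplings.

\medskip\noindent\emph{Comparison.} If $A_i$ are unitaries with $A_i=1+D_1(f1_{I_i})+D_2(f1_{I_i})+\cO_0(\delta^{6/5})$, then $A_n\cdots A_1-U_f(t,s)=\cO_0(\delta^{1/5})$.

\medskip\noindent\emph{Continuity.} If $f_n\to f$ in $L^2$ within a controlled family, then $U_{f_n}(t,s)\to U_f(t,s)$ strongly.

\medskip\noindent The second follows from the first, since $D_j(f_n1_I)\to D_j(f1_I)$ for each $I$.

\subsection{Causality and covariance}

The local $S$-matrix is $S(f)=U_f(\infty,-\infty)$.

\begin{thm}\label{causal}
\begin{enumerate}
\item If $\supp f\cap J^-(\supp h)=\emptyset$, then for every coupling $g$
\[
S(f+g+h)=S(f+g)S(g)^{-1}S(g+h).
\]
\item Let $\Delta$ be a compact set at time $t$ and $B\in\fA_0(\Delta)$. Let $G$ be the part of $J^+(\Delta)\cup J^-(\Delta)$ between the times $s$ and $t$. Then $U_f(t,s)^*BU_f(t,s)$ depends only on $f$ near $G$, and it lies in $\fA_0(O)$ for every neighbourhood $O$ of $G$.
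\end{enumerate}
\end{thm}

\begin{proof}
Let $f,h$ be as in 1. If $x\in\supp f$ and $y\in\supp h$ are causally related, then $x$ is later than $y$ by a fixed amount. So \eqref{D2} and locality of the vertices give
\[
D_2(f+h)=D_2(f)+D_2(h)+D_1(f)D_1(h).
\]
By continuity the same holds for $f1_I$ and $h1_I$. Thus $A_i=U_f(t_i,t_{i-1})U_h(t_i,t_{i-1})$ satisfies the hypothesis of the comparison principle for $f+h$. For $j>i$, the factors $U_h(t_j,t_{j-1})$ and $U_f(t_i,t_{i-1})$ are localized in spacelike separated sets, and so they commute. Hence
\begin{equation}\label{fact}
U_{f+h}(t,s)=U_f(t,s)U_h(t,s),\qquad s\le t.
\end{equation}

Shift the boundary of $J^-(\supp h)$ slightly to the future. This gives a graph of Lipschitz constant at most $1$ which has $\supp f$ strictly above it and $\supp h$ strictly below. Multiplying $g$ by mollified indicator functions, we obtain couplings $g_n^\pm$ supported strictly above and below the graph, with $g_n^++g_n^-\to g$ in $L^2$ in a controlled family. For $g_n^++g_n^-$ the identity in 1 follows by applying \eqref{fact} to each of its four terms. Continuity gives it for $g$.

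For 2, let $s<t$ and split $f$ in the same way along a slight future shift of the boundary of $J^-(\Delta)$. Then $U_{f_n^+}(t,s)$ commutes with $B$. So the operator in question is the strong limit of $U_{f_n^-}(t,s)^*BU_{f_n^-}(t,s)$. Between the times $s$ and $t$, the $f_n^-$ are supported in an arbitrarily small neighbourhood of $G$. The case $s>t$ is symmetric.
\end{proof}

For a conformal map $\chi$ define $f^\chi=(\sigma^\chi,P^\chi)$ by
\begin{equation}\label{trafo}
\sigma^\chi\circ\chi=\Omega^{-1}\sigma,\qquad P^\chi\circ\chi=\Omega^{-2}\Big(P+\frac{\log\Omega}{2\pi}\tr\sigma^*\sigma\Big).
\end{equation}

\begin{thm}\label{cov}
We have $Y_\chi S(f)Y_\chi^*=e^{i\zeta(f)}S(f^\chi)$. The real number $\zeta(f)$ depends on $f$ only through $\tr\lambda^*\lambda$ and the coefficient of $\phi^2$ in $P$.
\end{thm}

\begin{proof}
Since $Y_\chi O_A(x)Y_\chi^*=\Omega(x)O_A(\chi x)$, conjugation by $Y_\chi$ maps $D_1(f)$ to $D_1(f^\chi)$. It maps $T^t_\eta(\sigma)$ to $T^\tau_\eta(\sigma^\chi)$, where $\tau=t\circ\chi^{-1}$ and $a_+a_-=\Omega^{-2}\circ\chi^{-1}$. Lemma~\ref{anom} and \eqref{D2} give
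\[
Y_\chi D_2(f)Y_\chi^*=D_2(f^\chi)+i\zeta(f).
\]
Here $\zeta$ is real, has the stated dependence, and is additive on couplings with disjoint supports. By theorem~\ref{second} it is continuous for $L^2$ convergence in controlled families, and there it is bounded by $C|\supp f|^{4/5}$.

Cover the times in $\supp f$ by intervals $I_i$ of length $\delta$. Let $f_i=\beta_i(t)f$, where $\beta_i$ is a mollified indicator function supported inside $I_i$. The $f_i^\chi$ form a controlled family, and their supports have area $O(\delta)$. Apply lemma~\ref{davie} to $f_i^\chi$ on the whole time axis. We find
\[
A_i:=e^{i\zeta(f_i)}Y_\chi^*S(f_i^\chi)Y_\chi=1+D_1(f_i)+D_2(f_i)+\cO_0(\delta^{6/5}).
\]
Once the $\beta_i$ are close enough to $1_{I_i}$, we may replace $f_i$ by $f1_{I_i}$ on the right. The map $\chi$ preserves the causal order, so \eqref{fact} gives
\[
A_n\cdots A_1=e^{i\zeta(\tilde f)}Y_\chi^*S(\tilde f^\chi)Y_\chi,\qquad\tilde f=\textstyle\sum f_i .
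\]
By comparison, this differs from $S(f)$ by $\cO_0(\delta^{1/5})$. Let first $\beta_i\to1_{I_i}$, using continuity, and then $\delta\to0$.
\end{proof}

\subsection{The interacting fields}

Let $\Phi$ be $\phi$ or a component of $\psi$ or $\psi^*$. We define
\[
\Phi_f(h)=\int U_f(t,-\infty)^*\,\Phi(t,h(t,\cdot))\,U_f(t,-\infty)\,dt .
\]
This operator and its derivatives with respect to parameters in $f$ are $\cO(\int\|h(t,\cdot)\|_2\,dt)$.

Differentiating at finite $\Lambda$ and using theorem~\ref{prop}, we obtain Bogoliubov's formula
\[
\phi_f(h)=iS(f)^{-1}\partial_\eps S(f+\eps h\phi)\big|_{\eps=0}.
\]
For the Dirac field, adjoin one further, uncoupled Dirac field $\psi'$, and add $\eps h\psi_\mp'^*\psi_\pm+\text{h.c.}$ to the interaction. This changes an off-diagonal entry of the mass matrix, and it changes $\tr\sigma^*\sigma$ only at order $\eps^2$. The commutator of $iS^{-1}\partial_\eps S$ with a smeared $\psi'_\mp$ is, up to sign, $\psi_{\pm,f}(he)$. Here $e$ is the free solution given by the anticommutator, and it can be chosen without zeros. So all the fields are determined by $S$, and two consequences follow.

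First, by theorem~\ref{cov},
\begin{equation}\label{fcov}
Y_\chi\phi_f(x)Y_\chi^*=\phi_{f^\chi}(\chi x),\qquad Y_\chi\psi_{\pm,f}(x)Y_\chi^*=\chi_\pm'^{1/2}\psi_{\pm,f^\chi}(\chi x).
\end{equation}

Secondly, we have the usual independence of the distant interaction \cite{BF}. Let $f'=f$ near a compact causally convex set $G$. Write $f'-f=b_++b_-$ with $\supp b_\pm\cap J^\mp(G)=\emptyset$. Two applications of theorem~\ref{causal}.1 give
\begin{equation}\label{adia}
\Phi_{f'}(h)=Z^{-1}\Phi_f(h)Z,\qquad Z=S(f)^{-1}S(f+b_-),\qquad\supp h\subset G.
\end{equation}

Note also that $S(f)$ and its inverse preserve $\D_\infty$. Indeed $e^{-isH_0}S(f)e^{isH_0}=S(f_s)$, where $f_s(t,\cdot)=f(t+s,\cdot)$, and this is smooth in $s$ by theorem~\ref{prop}.

Composite fields are defined by Bogoliubov's formula too. Let $F_f(h)$ be $iS^{-1}\partial_\eps S$ for the substitution $\phi\to\phi+\eps h$ in $f$. Define $(\sigma\psi_-)_f$ and $(\sigma^*\psi_+)_f$ by adding $\eps h\psi_+'^*\sigma\psi_-$ or $\eps h\psi_-'^*\sigma^*\psi_+$ and its adjoint to the interaction, and proceeding as above.

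\begin{lem}\label{eom}
The field $\partial_t\phi_f$ is $U_f(t,-\infty)^*\pi\,U_f(t,-\infty)$, and
\[
\square\phi_f+F_f=0,\quad i(\partial_t+\partial_1)\psi_{+,f}=(\sigma\psi_-)_f,\quad i(\partial_t-\partial_1)\psi_{-,f}=(\sigma^*\psi_+)_f .
\]
\end{lem}

\begin{proof}
For a test function $h$, let $X(t)$ be one of
\[
\int\phi h\,dx^1,\qquad\int(\phi\,\partial_th-\pi h)\,dx^1,\qquad\int\psi_\pm h\,dx^1 .
\]
Integrate $\frac d{dt}U_\Lambda^*X(t)U_\Lambda$ over all times. The free evolution of $X$ gives the linear terms of the equations. The commutator $[H_\Lambda(t),X(t)]$ replaces one free field in $H_\Lambda(t)$ by a mollified smooth free solution. At time $t$ this solution equals $0$ in the first case and $h$ in the other two, up to a constant factor.

Replace the mollified solution by this value at the centre of the mollifier $\rho_\Lambda$. The result is zero in the first case and the cutoff composite field otherwise. The error from $Q_\Lambda$ is $\cO(K^{-1}\log\Lambda)$. The error from $V_\Lambda$ is a field $J^K$, $\psi^K$ or $\phi^K\psi^K$, smeared with a bounded function supported in a time strip of width $2/\Lambda$. It is $\cO(\Lambda^{-1/3})$, by \eqref{L2} for $J^K$ and by \eqref{HS} at each fixed time for the others. The commutator with $\psi'$ in the definition of the composite fields produces an error of the same kind. Now apply theorem~\ref{prop}.
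\end{proof}

\section{The model on a curved spacetime and its singularity structure}

We can now state the main result.

\begin{thm}\label{main}
Let the parameters $m_0^2,\kappa,m,\lambda$ in \eqref{lagr} be arbitrary. On every two-dimensional globally hyperbolic spacetime $\Mf$ there are operator valued distributions $\phi_\Mf,\psi_\Mf$ on the invariant domain $\D$. They generate von Neumann algebras $\fA_\Mf(O)$, for $O$ open and relatively compact, and a $C^*$-algebra $\fA(\Mf)$, with the following properties.
\begin{enumerate}
\item The fields are limits of cutoff Heisenberg fields and depend smoothly on the parameters. They satisfy the canonical commutation and anticommutation relations and the renormalized field equations of \eqref{lagr}.
\item $\Mf\mapsto\fA(\Mf)$ is a locally covariant quantum field theory. Embeddings induce injective homomorphisms, functorially, which are locally implemented by unitaries that intertwine the fields. Algebras of spacelike separated regions commute in the graded sense. An embedding whose image contains a Cauchy surface induces an isomorphism.
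\item Every unit vector $\Psi\in\D_\infty$ defines a state satisfying the microlocal spectrum condition.
\item In these states, the wave front sets of $\la\phi_\Mf(x)\phi_\Mf(y)\ra$ and $\la\psi_\Mf(x)\overline\psi_\Mf(y)\ra$ contain $\mathcal H$. They equal $\mathcal H$ over all pairs $x\neq y$ joined by at most one null geodesic. The polarization set of the second function contains the free polarization.
\item If $\lambda\neq0$, then $\la\psi_\Mf^*\psi_\Mf\phi_\Mf\ra\neq\la\psi_\Mf^*\psi_\Mf\ra\la\phi_\Mf\ra$ in each of these states. In particular none of them is quasi-free.
\end{enumerate}
\end{thm}

If the Cauchy surfaces are noncompact, the restriction in 4 excludes only the diagonal.

\subsection{Local covariance}

Fix a chart and put $\sigma_0=m+\lambda\phi$. On $\Mf\subset\Cy$ define
\begin{equation}\label{fM}
f_\Mf=\Big(a\sigma_0,\ a^2\Big[\tfrac12(m_0^2+\kappa R)\phi^2-\frac{\log a}{2\pi}\tr\sigma_0^*\sigma_0\Big]\Big).
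\end{equation}
The last term turns the counterterm $\log\Lambda$ into $\log(\Lambda/a)$, the logarithm of the cutoff measured with $g$. Under a conformal map, $a$ becomes $(a/\Omega)\circ\chi^{-1}$. Formula \eqref{fM} then transforms exactly according to \eqref{trafo}.

Choose $\beta\in C^\infty(\Mf)$ equal to $1$ for $t\ge0$ and to $0$ in the past of some earlier Cauchy surface. Let $f=\varphi f_\Mf$, where $\varphi\in C_0^\infty(\Mf)$ equals $1$ on a large compact set. Define
\begin{equation}\label{fields}
\phi_\Mf=Z^{-1}\phi_fZ,\qquad\psi_\Mf=a^{-1/2}Z^{-1}\psi_fZ,\qquad Z=S(f)^{-1}S(\beta f).
\end{equation}
Apart from the factor $a^{-1/2}$, the field at time $t$ is the free field conjugated by $U_f(t,0)U_{\beta f}(0,-\infty)$.

On a given compact set, these fields do not depend on $\varphi$ once $\varphi=1$ on a large enough set. To see this, apply theorem~\ref{causal}.2 twice, to the sharp time Dirac fields and Weyl operators. The causal shadow of a compact set, cut off at $\Sigma$, is compact in $\Mf$. So is the intersection of the past of a compact set with $\supp\beta$. Thus \eqref{fields} defines fields on all of $\Mf$. Statement 1 follows from theorem~\ref{prop} and lemma~\ref{eom}.

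Let $\fA_\Mf(O)$ be the commutant of the set of bounded operators that commute weakly on $\D$ with all fields smeared in $O$. Let $\fA(\Mf)$ be the norm closure of the union of these algebras.

A bounded operator commutes weakly with the smeared fields in $O$ if and only if it does so with the sharp time fields $\phi_\Mf,\partial_t\phi_\Mf,\psi_\Mf,\psi_\Mf^*$ in $O$. The sharp time scalar fields are essentially self-adjoint on $\D$, being conjugates of free fields by unitaries that map $\D$ onto itself. Weak commutation with them is therefore equivalent to commutation with their Weyl operators. So $\fA_\Mf(O)$ is generated by the conjugates of the algebras $\fA_0(\Delta)$ with $\Delta\subset O$. Graded commutativity now follows from theorem~\ref{causal}.2. The same theorem shows that $\fA_\Mf(O)$ lies in the algebra generated by the time zero fields on a compact subset of $\Sigma$.

Let $\iota:\Mf\to\Mf'$ be an embedding, and let $O$ lie in a compact causally convex set $G\subset\Mf$. Near $\supp f$, the map $\iota$ is given in the charts by a conformal map $\chi$ of $\Cy$. Then $f^\chi=f_{\Mf'}$ near $\chi(G)$. The spin frames agree up to a sign, which is implemented by the grading.

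If the two values of $\nu$ differ, then $\Mf$ has noncompact Cauchy surfaces, and the null geodesics through $\supp f$ omit an interval of each family. We then use the second unitary of section 2.2, with phases that are constant outside these intervals. It intertwines the cutoff Hamiltonians up to a scalar, and hence the interacting fields.

Combining \eqref{fcov}, \eqref{adia} and \eqref{fields}, we get a unitary $Y_O$ which preserves $\D$ and $\D_\infty$ and satisfies
\[
Y_O\Phi_\Mf(h)Y_O^*=\Phi_{\Mf'}(\iota_*h),\qquad\supp h\subset O .
\]
It maps $\fA_\Mf(O)$ onto $\fA_{\Mf'}(\iota O)$. Two such unitaries differ by an operator commuting with the fields in $O$, so they induce the same map on $\fA_\Mf(O)$. These maps are therefore consistent for different $O$ and compose correctly. They define an isometric homomorphism $\fA(\Mf)\to\fA(\Mf')$.

For $\iota=\mathrm{id}$ this shows that the theory does not depend on the chart or on $\beta$. If $\iota(\Mf)$ contains a Cauchy surface of $\Mf'$, it contains a smooth spacelike one. In a chart adapted to that surface, the time zero fields generate $\fA(\Mf')$, so the homomorphism is onto. This proves statement 2.

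\subsection{The wave front set}

By \eqref{fields} it suffices to consider $\la\Psi,\Phi_{1,f}(x_1)\cdots\Phi_{n,f}(x_n)\Psi\ra$ for a smooth coupling $f$ and $\Psi\in\D_\infty$.

Let $h_i=b_ie^{i\xi_ix}$, where the $b_i$ are fixed test functions of small support. For $0\le j<n$ put
\[
\Xi=\Phi_{j+1,f}(h_{j+1})\cdots\Phi_{n,f}(h_n)\Psi,\qquad E=\sum_{i>j}\xi_i(\partial_t).
\]
Translation in time gives
\[
e^{-is(E+H_0)}\Xi=\prod_{i>j}\Phi_{i,f_s}\big(b_i(t+s,x^1)e^{i\xi_ix}\big)\,e^{-isH_0}\Psi .
\]
By theorem~\ref{prop}, the right side is smooth in $s$, and its derivatives are bounded uniformly in the $\xi_i$. So $\|(E+H_0)^r\Xi\|\le C_r$ for all $r$. Since $H_0\ge0$, we get $\|\Xi\|\le C_rE^{-r}$ for $E>0$.

The vector $\Phi_{j,f}(h_j)^*\cdots\Phi_{1,f}(h_1)^*\Psi$ is uniformly bounded. Hence $E\le0$ at every point of the wave front set. For $j=0$ the same argument applies to the complex conjugate and gives $E=0$. Thus on the wave front set
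\begin{equation}\label{partial}
\sum_{i\le j}\xi_i(X)\ge0\quad(j<n),\qquad\sum_{i\le n}\xi_i(X)=0,
\end{equation}
where $X=\partial_t$.

Now apply this to $f^\chi$ and $Y_\chi\Psi\in\D_\infty$. By \eqref{fcov}, the relations \eqref{partial} hold for every vector field
\[
X=\chi_+'(u_+)^{-1}\partial_{u_+}+\chi_-'(u_-)^{-1}\partial_{u_-}.
\]
On the finitely many null geodesics through $x_1,\dots,x_n$, the two coefficients can be given arbitrary positive values. Write $\xi_i=\alpha_i^+du_++\alpha_i^-du_-$. Fix a null geodesic $\ell$ on which $u_\pm$ is constant, and let all values except the one on $\ell$ tend to zero. We find that
\[
s_j=\sum_{i\le j,\ x_i\in\ell}\alpha_i^\pm
\]
is nonnegative for all $j$ and vanishes for $j=n$.

Join consecutive indices $j<j'$ with $x_j,x_{j'}\in\ell$ by an edge along $\ell$ carrying the covector $s_j\,du_\pm$, omitting the edge if $s_j=0$. The segment lies in $\Mf$ by causal convexity. The covector $du_\pm$ is parallel along it, because $u_\pm$ solves the eikonal equation. Doing this for each $\ell$ produces a graph as in the definition of $\Gamma_n$. This proves statement 3.

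\subsection{The two and three point functions}

Over a pair $x\neq y$ joined by at most one null geodesic, $\Gamma_2$ and $\mathcal H$ coincide. For statement 4 it remains to prove the lower bounds. We treat a geodesic on which $u_+$ is constant; the other family is analogous.

Let $h_E=he^{iEu_+}$ with $E\to\infty$, and let $X$ be $\psi_\pm$ or $E^{1/2}\phi$, smeared with $h_E$ at a fixed time. Then $X=\cO(1)$, and up to a rapidly decreasing error it contains only modes of size at least $E/2$. Hence $[H_\Lambda,X]=\cO(\Lambda^CE^{-1})$. By theorem~\ref{prop},
\[
[U_f,X]=\cO(\Lambda^{-\theta'}+\Lambda^CE^{-1}).
\]
This tends to zero if $\Lambda$ is a small power of $E$. So $\psi_f(h_E)$ and $E^{1/2}\phi_f(h_E)$ may be replaced in the limit by the free fields.

The free $\psi_-(h_E)$ decreases rapidly. Up to rapidly decreasing errors, the free $\psi_+(h_E)$ and $E^{1/2}\phi(h_E)$ are annihilation operators that tend to zero on $\D$. Only the anticommutator or commutator survives. Let $b(x,y)$ be supported near a pair of points on the geodesic, with the branches of $u_+$ chosen to agree there. Expanding $b$ in products, we obtain
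\begin{multline}\label{lead}
\lim_{E\to\infty}\iint b\,e^{iE(u_+(x)-u_+(y))}\la\Psi,\psi_f(x)\psi_f^*(y)\Psi\ra\\
=\Pi_+\iint b\,\delta(u_+(x)-u_+(y)),
\end{multline}
where $\Pi_+$ is the projection on positive chirality. For the scalar field the same holds after multiplication by $E$, with a positive constant in place of $\Pi_+$. Thus $\mathcal H$ lies in both wave front sets, and the leading singularities are those of the free fields.

Suppose that a classical operator of order zero, with principal symbol $\mathsf a$, maps the Dirac two point function to a smooth function. Its transpose multiplies the oscillating test function in \eqref{lead} by $\mathsf a+O(1/E)$. Since $b$ is arbitrary, \eqref{lead} forces $\mathsf a$ to annihilate $\Pi_+$ at the point of $\mathcal H$ in question. For $\xi=du_+$ the matrix $\Pi_+\gamma^0$ is a multiple of $\xi_\mu\gamma^\mu$. Parallel transport in two dimensions acts on each chirality by a scalar. So this is the free polarization, and statement 4 is proved.

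For statement 5, let $h\neq0$ be a real test function of small support in $\Sigma$. Put $\Psi_0=U_f(0,-\infty)Z\Psi$ and
\[
X_\delta=U_f(\delta,0)^*\pi(\delta,h)U_f(\delta,0)-\pi(0,h).
\]
By lemma~\ref{davie} and interpolation with theorem~\ref{prop}, $U_f(\delta,0)=1+D_1(f1_{[0,\delta]})+\cO(\delta^{3/4})$. Hence
\[
X_\delta=B_\delta+\cO(\delta^{3/4}),\qquad B_\delta=-\int_{0<t<\delta}a\tilde h\,(\psi_+^*\lambda\psi_-+\text{h.c.}),
\]
where $\tilde h$ is the free solution with Cauchy data $(h,0)$.

The Wick kernels of $\delta^{-1/2}B_\delta$ are bounded in $\ell^2$ and tend to zero pointwise. By Parseval's formula, the squared norm of the pair creation kernel tends to a constant $c>0$, proportional to $\tr\lambda^*\lambda\int a^2h^2\,dx^1$. Therefore
\[
\la\Psi_0,B_\delta\Psi_0\ra=o(\delta^{1/2}),\qquad\|B_\delta\Psi_0\|^2=c\delta+o(\delta).
\]
This is clear for vectors with finitely many occupied modes, and it extends to $\D$ by \eqref{HS}. It follows that
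\[
\la B_\delta X_\delta\ra-\la B_\delta\ra\la X_\delta\ra=c\delta+o(\delta)\neq0
\]
in the state $\Psi_0$, for small $\delta$.

Now $X_\delta$ corresponds to a difference of values of $\partial_t\phi_\Mf$. The operator $B_\delta$ corresponds to a limit of sums of products $\psi_\Mf^*\psi_\Mf$ on $\Sigma$. If the three point function factorized, the last expression would vanish. This proves statement 5 and completes the proof of theorem~\ref{main}.\qed

\section{Outlook and conclusion}

In two dimensions, the programme of describing interacting Dirac fields on curved spacetimes by their singularities can thus be completed without perturbation theory. The Yukawa model exists on every globally hyperbolic spacetime, it is locally covariant, and it has states whose singularities follow light rays. By theorem~\ref{prop}, the Taylor coefficients of $S(\eps f)$ are the limits of those of the cutoff theory. The renormalized perturbation series is therefore asymptotic to the exact $S$-matrix.

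Some questions are left open. For the polarization set we have proved an inclusion only. Dencker's definition uses classical symbols, and logarithmic corrections of lower order may well enlarge the set in an interacting theory. We have not selected a distinguished state, nor shown that every state obeying the microlocal spectrum condition is locally normal to those constructed here. A self-interaction $\phi^4$ is not covered, because step 1 in the proof of theorem~\ref{number} uses that $B$ is quadratic. In higher dimensions the conformal reduction is lost and the interaction is more singular in time, so further ideas will be needed there.

\end{document}
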